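\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mp}{\mathcal{M}_+}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Resolution into a train of pulsons]{Resolution into a train of pulsons for the Holm--Staley equations with a smooth kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Holm--Staley equations $m_t+um_x+bu_xm=0$, $u=g*m$, have traveling waves $cg(x-ct)$ called pulsons. Numerical experiments suggest that for $b>1$ confined data break up into an ordered train of pulsons. We prove such a resolution for every $b>1$, for smooth decaying kernels which decrease from a nondegenerate maximum, and for every finite non-negative initial momentum. The convergence holds in $|x|>\beta t$ for all $\beta>0$, and on the whole line in time average. For $b=2$ it holds on the whole line without averaging. The monotonicity of the kernel is also necessary. In addition, we show that pulsons are orbitally and asymptotically stable, and that every nonzero compactly supported non-negative momentum emits a pulson. For general $b$ the only conservation law we use is the total momentum.
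\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
We study the long-time behavior of the equations
\begin{equation}\label{eq}
m_t+um_x+bu_xm=0,\qquad u=g*m,\qquad t\in\R,\ x\in\R,
\end{equation}
where $b$ is a real parameter and $g$ is an even kernel with $g(0)=1$. They were introduced by Fringer and Holm \cite{FH} for $b=2$, and by Holm and Staley \cite{HS} in general. For $g=e^{-|x|}$ one obtains the $b$-family, whose integrable members are the Camassa--Holm equation ($b=2$, \cite{CH}) and the Degasperis--Procesi equation ($b=3$). For $b=2$ and positive definite $g$, equation \eqref{eq} describes the geodesics of a right-invariant metric on the diffeomorphism group of the line. Set
\[
M(m):=\int dm\qquad\hbox{and}\qquad E(m):=\iint g(x-y)\,dm(x)\,dm(y).
\]
The total momentum $M$ is conserved for every $b$, and the energy $E$ is conserved for $b=2$. The equation is invariant under translations and under $(t,x)\mapsto(-t,-x)$.

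For each $c>0$, equation \eqref{eq} has the \emph{pulson} solution $m=c\delta_{ct}$, $u=cg(x-ct)$. More generally, $m=\sum_ip_i(t)\delta_{q_i(t)}$ is a solution whenever
\begin{equation}\label{ode}
\dot q_i=\sum_jp_jg(q_i-q_j),\qquad \dot p_i=-(b-1)p_i\sum_jp_jg'(q_i-q_j).
\end{equation}
Fringer and Holm observed numerically, for the Gaussian and several other kernels, that confined data split into pulsons sorted by height. They conjectured that pulsons dominate the initial value problem for most kernels and data. Holm and Staley identified $b>1$ as the range in which pulsons should be the stable waves.

The rigorous theory concerns the exponential kernel, whose pulsons are called peakons. For the Camassa--Holm equation, orbital stability is due to Constantin and Strauss \cite{CS} for one peakon, and to El Dika and Molinet \cite{EM} for trains. Eckhardt and Teschl \cite{ET} obtained resolution into peakons by inverse spectral theory. Molinet \cite{Mo,Mo2} proved a rigidity theorem for the $b$-family and deduced asymptotic stability for $b=2,3$. Palacios \cite{Pa} proved orbital and asymptotic stability of peakon trains for the related Novikov equation. Recently, Chen and Qiao \cite{CQ} proved orbital stability of a peakon for all $b>1$, among solutions with momentum of one sign.

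For smooth kernels we know of no published theorem on the asymptotics of general solutions, and of no stability theorem for pulsons when $b\neq2$. These are the questions we address.

\subsection{Initial data space}
Throughout the paper $b>1$, and the kernel satisfies the following conditions.
\begin{itemize}
\item[(G1)] $g\in W^{3,\infty}(\R)$ is even, $g(0)=1$, $\gamma:=-g''(0)>0$, $g(x)\to0$ as $|x|\to\infty$, and $|g'(x)|\le C_g(1+x^2)^{-1}$.
\item[(G2)] $g'(x)\neq0$ for all $x\neq0$.
\end{itemize}
Thus $g$ is positive and decreasing on $(0,\infty)$. Examples are $e^{-x^2}$, $\operatorname{sech}^px$ for $p>0$, $(1+x^2)^{-p}$ for $p\ge\frac12$, and the normalized Green function of $(1-\partial_x^2)^s$ for $s\ge2$. The class is closed under dilations and finite convex combinations.

Our initial momenta belong to the cone $\Mp$ of finite non-negative Radon measures on $\R$. Each of them generates a global solution (Proposition \ref{gwp}). We write $\sigma_n\rightharpoonup\sigma$ for convergence against the space $C_0(\R)$ of continuous functions vanishing at infinity, and we set
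\[
\|\sigma\|_*:=\sup\Big\{\int\phi\,d\sigma:\ \|\phi\|_{L^\infty}\le1,\ \|\phi'\|_{L^\infty}\le1\Big\}.
\]
This norm controls $\|g*\sigma\|_{W^{2,\infty}}$.

\subsection{Main results}

\subsubsection{Orbital stability}
We begin with a single wave.

\begin{thm}[Orbital stability of pulsons]\label{T1}
Let $c>0$. For every $\varepsilon>0$ there is $\delta>0$ such that, if $m_0\in\Mp$ and $\|m_0-c\delta_0\|_*\le\delta$, then
\[
\sup_{t\in\R}\,\inf_{y\in\R}\|m(t)-c\delta_y\|_*\le\varepsilon .
\]
\end{thm}

\subsubsection{Long-time asymptotics}
Our main result assumes neither smallness nor closeness to a train.

\begin{thm}[Resolution into a train of pulsons]\label{T2}
Let $m_0\in\Mp$. There exist $N\in\{0,1,\dots,\infty\}$, speeds $c_1\ge c_2\ge\dots>0$ with $\sum_{j=1}^Nc_j\le M(m_0)$, and $C^1$ functions $x_j$ such that, as $t\to+\infty$,
\[
\dot x_j(t)\to c_j,\qquad x_j(t)-x_{j+1}(t)\to+\infty,\qquad m(t,\cdot+x_j(t))\rightharpoonup c_j\delta_0 .
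\]
Moreover, setting $S(t):=\sum_{j=1}^Nc_j\delta_{x_j(t)}$, the following holds.
\begin{enumerate}
\item There are measures $0\le r(t)\le m(t)$ such that $\|m(t)-S(t)-r(t)\|_*\to0$ and $r(t,\{|x|>\beta t\})\to0$ for every $\beta>0$. In particular,
\[
\lim_{t\to+\infty}\|u(t)-g*S(t)\|_{W^{2,\infty}(|x|>\beta t)}=0 .
\]
\item On the whole line,
\[
\lim_{T\to+\infty}\frac1T\int_0^T\|u(t)-g*S(t)\|_{W^{2,\infty}(\R)}\,dt=0 .
\]
\item If $b=2$, then $\sum_jc_j^2=E(m_0)$, and both $\|u(t)-g*S(t)\|_{W^{2,\infty}(\R)}$ and $E(m(t)-S(t))$ tend to zero.
\end{enumerate}
\end{thm}

For $b=2$ and $m_0\ne0$, item (3) shows that the train is not empty. For confined data this is true for every $b>1$.

\begin{thm}[Emergence of a pulson]\label{T3}
There is $\rho_0>0$, depending only on $g$, with the following property. If the support of $m_0\in\Mp$ has a largest point $R_0$, then $N\ge1$ and
\[
c_1\ge\int\Big(1-\Big(\frac{R_0-x}{\rho_0}\Big)^{\frac32(b-1)}\Big)_+dm_0(x)>0 .
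\]
\end{thm}

Theorems \ref{T1} and \ref{T2} together give the following.

\begin{cor}[Asymptotic stability of pulsons]\label{C1}
Let $0<\varepsilon<c$. If $m_0\in\Mp$ and $\|m_0-c\delta_0\|_*$ is small enough, then $N\ge1$, $|c_1-c|\le\varepsilon$ and $\sum_{j\ge2}c_j\le\varepsilon$.
\end{cor}

\begin{rem}
Among kernels satisfying (G1), the conclusion of Theorem \ref{T2} holds for all data if and only if (G2) holds. Indeed, if $g'(d)=0$ with $d>0$, then by \eqref{ode} the rigid pair $\delta_{vt}+\delta_{vt+d}$, $v=1+g(d)$, is a solution. When $b=1$ this pair is a solution for every $d$, so the theorem also fails at $b=1$.
\end{rem}

\begin{rem}
For $b\ne2$ we do not know whether the average in (2) can be removed. Our proof does not exclude rare concentrations in the region $x=o(t)$. We do not claim that the speeds are distinct, or that $\sum_jc_j=M(m_0)$. Kernels with a corner, such as $e^{-|x|}$, are not covered.
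\end{rem}

Our scheme is taken from Palacios \cite{Pa}, who builds on \cite{MM,MMT,EM,Mo}. There, localized conservation laws measure the distance of each bump to a peakon, almost monotonicity controls the exchanges between bumps, and the bumps are identified inductively starting from the fastest. Two things are missing in our setting.

First, there is no energy to localize. We use instead the functional $\iint|x-y|^{2(b-1)}dm\,dm$, which is invariant under transport by any quadratic velocity field. This is the classical M\"obius covariance of densities. We show that a localized version, corrected by an odd moment, bounds the momentum leaving a pulson by its initial defect and the momentum entering it. The functional is the analogue of the two-peakon invariant of \cite{DHH}. Chen and Qiao \cite{CQ} control that invariant by one-sided moments about a particle and by the flux through a moving boundary. A one-sided moment also appears in our proof of Theorem \ref{T3}.

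Second, the data are not close to a train. We show that momentum traveling at a positive average speed must concentrate at its leading edge. This is a version, for solutions which are not localized, of the mechanism in Molinet's rigidity theorem \cite{Mo,Mo2}, where the right end of the support carries an atom of nondecreasing mass.

\subsection{Organization of this paper}
Section \ref{s2} collects the basic properties of the flow. Section \ref{s3} contains the estimates near one pulson and the proof of Theorem \ref{T1}. In Section \ref{s4} we show how pulsons form. Section \ref{s5} completes the proofs of the remaining results. Three technical proofs are given in the appendix.

\section{Preliminaries}\label{s2}

\subsection{Notation}
We set
\[
a:=b-1>0,\qquad \omega:=1-g,\qquad f:=-g'\ \hbox{ on }[0,\infty).
\]
The function $f$ is continuous and positive on $(0,\infty)$. By (G1) and interpolation, $g,g',g''\in C_0(\R)$. We write $m(t,I)$ for the momentum of a set $I$, and $M>0$ for the total momentum. Constants depending on $M$ can be chosen in terms of any upper bound for it.

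\subsection{Global well-posedness}
Equation \eqref{eq} reads $m_t+(um)_x+au_xm=0$. We solve it along characteristics:
\begin{equation}\label{lag}
q_t=u(t,q),\qquad p_t=-ap\,u_x(t,q),\qquad m(t)=q(t,\cdot)_\#\big(p(t,\cdot)m_0\big),
\end{equation}
with $q(0,x)=x$, $p(0,x)=1$ and $u=g*m$. Here $\#$ denotes the push-forward. For smooth data this gives the classical solution.

\begin{prop}\label{gwp}
For $m_0\in\Mp$, system \eqref{lag} has a unique global solution. It satisfies $m(t)\in\Mp$, $m(t,\R)=M$, $0\le u\le M$ and $\|u(t)\|_{W^{3,\infty}}\le CM$. Moreover:
\begin{enumerate}
\item Over a time span $\tau$, the distance between two characteristics and the momentum carried by a set of characteristics change by factors in $[e^{-C_0\tau},e^{C_0\tau}]$, where $C_0=C_0(b,g,M)$.
\item If $\phi(t,x)$ is $C^1$, and bounded together with its first derivatives, then
\begin{equation}\label{weak}
\begin{aligned}
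\frac d{dt}\int\phi\,dm&=\int(\phi_t+u\phi_x-au_x\phi)\,dm\\
&=\int(\phi_t+u\phi_x)\,dm+a\iint_{x<y}\big(\phi(y)-\phi(x)\big)f(y-x)\,dm(x)\,dm(y).
\end{aligned}
\end{equation}
\item For every characteristic $\alpha(t)$,
\begin{equation}\label{flux}
\frac d{dt}m\big(t,(\alpha(t),\infty)\big)=a\iint_{x\le\alpha(t)<y}f(y-x)\,dm(x)\,dm(y)\ge0 .
\end{equation}
The momentum of $[\alpha(t),\infty)$ is nondecreasing as well.
\end{enumerate}
If $b=2$, then $E(m(t))$ is constant.
\end{prop}

\begin{proof}
This is proved in Section \ref{a1}.
\end{proof}

For $0<s<M$ we define the quantile
\[
X(t,s):=\sup\{x:\ m(t,[x,\infty))\ge s\}.
\]
Then $m(t,(X,\infty))\le s\le m(t,[X,\infty))$, and $m(t)$ is the image of Lebesgue measure on $(0,M)$ under $X(t,\cdot)$. The function $X$ is nonincreasing in $s$. It is nondecreasing in $t$, by item (3) and $u\ge0$.

\section{Orbital stability of a single pulson}\label{s3}

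In this section we fix $c\in(0,M]$.

\subsection{Modulation}
Let $\rho\in(0,1]$, to be chosen in Lemma \ref{local}. Let $\zeta$ be smooth and even, equal to $1$ on $[-\frac\rho2,\frac\rho2]$ and to $0$ outside $(-\rho,\rho)$, with $\zeta'>0$ on $(-\rho,-\frac\rho2)$. Let $\dist$ be a metric for the convergence $\rightharpoonup$ on non-negative measures of mass at most $M$. Given a curve $y(t)$, we set
\[
D(t):=\dist\big(m(t,\cdot+y(t)),c\delta_0\big).
\]

\begin{lem}\label{mod}
There is $d_0>0$ such that, if $\dist(\sigma,c\delta_0)\le d_0$, the function $y\mapsto\int(x-y)\zeta(x-y)\,d\sigma$ has exactly one zero in $[-\frac\rho2,\frac\rho2]$. This zero tends to $0$ as $\sigma\rightharpoonup c\delta_0$. A solution of
\begin{equation}\label{orth}
\int(x-y(t))\,\zeta(x-y(t))\,dm(t)=0
\end{equation}
given at one time continues as a $C^1$ curve as long as $D\le d_0$. Along it, $\dot y=c+o(1)$ and
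\[
w(t,\xi):=u(t,y(t)+\xi)-\dot y(t)=-c\,\omega(\xi)+o(1)\quad\hbox{in }C^2_{loc}(\R),
\]
where $o(1)$ tends to zero with $D(t)$.
\end{lem}

\begin{proof}
This is proved in Section \ref{a2}.
\end{proof}

We call such a curve a \emph{modulation curve}.

\subsection{Localized estimates}
Along a modulation curve we use the variable $\xi=x-y(t)$ and the localized measure $\nu:=\zeta(\xi)m(t)$. We set
\[
n:=\int d\nu,\quad \mu_r:=\int|\xi|^rd\nu,\quad Q:=\iint|\xi-\xi'|^{2a}d\nu\,d\nu,\quad F_\pm:=\int_{\pm\xi>0}|\zeta'(\xi)|\,dm .
\]
Up to constants, $F_+$ is the flux entering the pulson from the right and $F_-$ is the flux leaving it on the left. The next lemma replaces the localized conservation laws of \cite{Pa}.

\begin{lem}\label{local}
There are $\rho$, $d_1\le d_0$ and $C$, depending only on $b,g,c,M$, with the following property. Along any modulation curve with $D\le d_1$ we have $\mu_{2a+1}\le CQ$, and there is a $C^1$ function $\mathcal L(t)$ such that
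\begin{equation}\label{L}
\tfrac12Q\le\mathcal L\le2Q,\qquad \dot{\mathcal L}\le-C^{-1}F_-+CF_+ .
\end{equation}
\end{lem}

\begin{proof}
The constants in $O(\cdot)$ below do not depend on $\rho$, while $o(1)\to0$ as $d_1\to0$ with $\rho$ fixed. Let $F:=F_++F_-$. We have $n=c+o(1)$ and $\mu_r=o(1)$ for $r>0$. By Lemma \ref{mod} and the bound on $u_{xxx}$,
\[
w=w_0+w_1\xi-\tfrac12\Lambda\xi^2+O(|\xi|^3),\qquad w_\xi=w_1-\Lambda\xi+O(\xi^2),\qquad\Lambda=c\gamma+o(1),
\]
where $w_0,w_1,\Lambda$ depend only on $t$. Condition \eqref{orth} says that $\int\xi\,d\nu=0$. H\"older's and Jensen's inequalities give
\begin{equation}\label{HJ}
\mu_2\mu_{2a}\le n\mu_{2a+2},\qquad \mu_{2a+1}\le\frac1n\iint|\xi-\xi'|^{2a+1}d\nu\,d\nu\le\frac{2\rho}nQ .
\end{equation}

\textbf{Step 1: The derivative of $Q$.} Let $q,\tilde q$ be distinct characteristics with weights $p,\tilde p$. By \eqref{lag} and the error bound for the trapezoidal rule,
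\[
\frac d{dt}\log\big(p\tilde p\,|q-\tilde q|^{2a}\big)=a\Big(2\frac{u(q)-u(\tilde q)}{q-\tilde q}-u_x(q)-u_x(\tilde q)\Big)=O(|q-\tilde q|^2).
\]
Writing $Q$ as an integral against $m_0\otimes m_0$, we obtain
\begin{equation}\label{dQ}
\dot Q\le C_1\mu_{2a+2}+2\int h\,w\zeta'\,dm,\qquad h(\xi):=\int|\xi-\xi'|^{2a}d\nu(\xi')=c|\xi|^{2a}+o(1).
\end{equation}
Here $C_1$ does not depend on $\rho$, and the $o(1)$ is uniform for $|\xi|\le\rho$.

\textbf{Step 2: An odd moment.} For $\phi\in C^1(\R)$, identity \eqref{weak} gives
\[
\frac d{dt}\int\phi\,d\nu=\int(w\phi'-aw_\xi\phi)\,d\nu+\int\phi\,w\zeta'\,dm .
\]
The choices $\phi=1$ and $\phi=\xi$ yield
\begin{equation}\label{nw}
\dot n=-aw_1n+O(\mu_2+F),\qquad w_0=\Big(\frac12-a\Big)\frac{\Lambda\mu_2}n+O(\rho\mu_2+F).
\end{equation}
Now take $\phi=\xi|\xi|^{2a}$ and $V:=\int\phi\,d\nu$. Then
\[
\dot V=(2a+1)w_0\mu_{2a}+(a+1)w_1V-\frac\Lambda2\mu_{2a+2}+O(\rho\mu_{2a+2})+\int\phi\,w\zeta'\,dm .
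\]
To cancel the term containing $w_1$, set $\chi:=(n/c)^{(a+1)/a}=1+o(1)$ and $W:=\chi V$. Using \eqref{nw}, \eqref{HJ} and $|V|\le\rho\mu_{2a}=o(1)$, we find
\[
\chi^{-1}\dot W=-\frac\Lambda2\Big(\mu_{2a+2}-(1-4a^2)\frac{\mu_2\mu_{2a}}n\Big)+O(\rho\mu_{2a+2})+o(1)F+\int\phi\,w\zeta'\,dm .
\]
By \eqref{HJ}, the bracket is at least $\min\{1,4a^2\}\mu_{2a+2}$. Let $C_2:=\frac14c\gamma\min\{1,4a^2\}$. For $\rho$ small, and then $d_1$ small,
\begin{equation}\label{dW}
\dot W\le-C_2\mu_{2a+2}+o(1)F+\chi\int\phi\,w\zeta'\,dm .
\end{equation}

\textbf{Step 3: Conclusion.} Let $B:=C_1/C_2$ and $\mathcal L:=Q+BW$. Fix $\rho$ so small that \eqref{dW} holds and $8B\rho\le c$. For small $d_1$, estimate \eqref{HJ} gives $|BW|\le4B\rho Q/c\le Q/2$. By \eqref{dQ} and \eqref{dW},
\[
\dot{\mathcal L}\le\int\big(|\xi|^{2a}(2c+B\xi)+o(1)\big)w\zeta'\,dm+o(1)F .
\]
On the support of $\zeta'$, both the factor in parentheses and $-w$ lie between two positive constants once $d_1$ is small. Since $\zeta'\ge0$ for $\xi<0$, inequality \eqref{L} follows.
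\end{proof}

\subsection{Almost monotonicity property}
We now bound the incoming flux. With the induction of Section \ref{s5} in mind, we allow for pulsons that have already been identified further to the right.

\begin{defn}\label{lead}
A solution has \emph{$k$ leading pulsons} if there are $c_1,\dots,c_k>0$ and $C^1$ functions $x_1,\dots,x_k$ on $[0,\infty)$ such that, with $s_j:=c_1+\dots+c_j$, the following holds as $t\to+\infty$:
\begin{itemize}
\item[(a)] $m(t,\cdot+x_j)\rightharpoonup c_j\delta_0$, $\dot x_j\to c_j$ and $x_{j-1}-x_j\to\infty$, for $1\le j\le k$;
\item[(b)] $m(t,(x_j-1,\infty))\to s_j$, for $1\le j\le k$;
\item[(c)] $\int_0^\infty m(t,[x_k-L,x_k-1])\,dt<\infty$, for every $L>1$.
\end{itemize}
Here $x_0\equiv+\infty$ and $s_0=0$, so every solution has $0$ leading pulsons. We denote by $m^k(t)$ the restriction of $m(t)$ to $(-\infty,x_k(t)-1]$, with $m^0=m$.
\end{defn}

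From (a) and (b),
\begin{equation}\label{gap}
m(t,(x_k(t)-L,\infty))\to s_k\qquad\hbox{for every }L>0 .
\end{equation}
Given $K>0$ and $L\ge2$, we define
\[
G(x):=\big(e^{K\arctan x}-1\big)^2\ \hbox{ for }x\ge0,\qquad G(x):=0\ \hbox{ for }x\le0,
\]
\[
\theta(t,x):=\theta_0(x-x_k(t)+L),\qquad e(t):=m(t,[x_k-L-1,x_k-1]).
\]
Here $\theta_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. The function $e$ is integrable and tends to zero. For $k=0$ we have $\theta\equiv1$ and $e\equiv0$. For a curve $z(t)$ we set
\[
J(t):=\int G(x-z(t))\,\theta(t,x)\,dm(t).
\]
Clearly,
\begin{equation}\label{Jmass}
m^k(t,(z(t)+r,\infty))\le J(t)/G(r)+e(t)\qquad\hbox{for all }r>0 .
\end{equation}

\begin{lem}\label{AM}
Let $\kappa>0$. There are $K$, $L$ and $\eta_\kappa>0$, depending only on $\kappa,b,g,M$, with the following property. Suppose that $m$ has $k$ leading pulsons and that, on some time interval, a $C^1$ curve $z$ satisfies
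\begin{equation}\label{AMhyp}
m^k(t,(z,\infty))\le\eta_\kappa,\qquad (g*m^k)(t,x)\le\dot z-2\kappa\ \hbox{ for all }x>z .
\end{equation}
Then on this interval
\[
\dot J+\frac\kappa2\int G'(x-z)\,\theta\,dm\le Ce(t),
\]
where $C$ does not depend on $z$ or on the interval.
\end{lem}

\begin{proof}
This is proved in Section \ref{a3}.
\end{proof}

We combine Lemmas \ref{local} and \ref{AM}. Along a modulation curve, $J$ is always defined with $z=y+\frac\rho4$ and $\kappa=\frac c4\omega(\frac\rho4)$.

\begin{prop}\label{pers}
Suppose that $m$ has $k$ leading pulsons. There are $\delta\in(0,d_1)$ and $T_*\ge0$ with the following property. Let $y$ be a modulation curve on $[t_0,t_1]$, $t_0\ge T_*$, such that $D+J\le\delta$ on $[t_0,t_1]$ and $y(t_0)<x_k(t_0)-L-3$. Set $\Sigma:=J(t_0)+Q(t_0)+\int_{t_0}^\infty e$. Then, for $t\in[t_0,t_1]$ and $0<\varepsilon<\frac\rho2$,
\begin{align}
J(t)+\int_{t_0}^tF_-&\le C\Sigma,\label{p1}\\
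m^k(t,(y(t)+\varepsilon,\infty))&\le C_\varepsilon\Sigma+e(t),\label{p2}\\
m(t,(y(t)-\varepsilon,\infty))&\ge m\big(t_0,(y(t_0)-\tfrac\rho2,\infty)\big)-C_\varepsilon\Sigma .\label{p3}
\end{align}
If $k=0$, then $T_*=0$ and the constants depend only on $b,g,c,M$ and $\varepsilon$.
\end{prop}

\begin{proof}
Choose $T_*$ so that $m(t,[x_k-L-4,x_k-1])<\frac12\min\{c,\eta_\kappa,\kappa\}$ for $t\ge T_*$. If $\delta$ is small, then $m(t,[y-1,y+1])>\frac c2$. Hence $y$ never reaches $x_k-L-3$, and $\theta=1$ on $(-\infty,y+2]$.

We check \eqref{AMhyp}, with $o(1)\to0$ as $\delta\to0$. We have $m(t,[z,z+1])=o(1)$. By \eqref{Jmass} with $r=1$, it follows that $m^k(t,(z,\infty))\le\min\{\eta_\kappa,\kappa\}$ for small $\delta$. For $x>z$, the monotonicity of $g$ gives
\[
g*m^k(x)\le\kappa+u(z)=c-3\kappa+o(1)\le\dot z-2\kappa .
\]
Since $F_+\le C\int G'(x-z)\theta\,dm$, Lemma \ref{AM} yields $J(t)+\int_{t_0}^tF_+\le C\Sigma$. Lemma \ref{local} then yields $Q(t)+\int_{t_0}^tF_-\le C\Sigma$. This proves \eqref{p1}, and also
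\begin{equation}\label{tails}
\nu(t,\{|\xi|\ge\varepsilon\})\le\varepsilon^{-2a-1}\mu_{2a+1}\le C_\varepsilon\Sigma .
\end{equation}
Estimate \eqref{p2} follows from \eqref{tails} and \eqref{Jmass} with $r=\frac\rho4$.

Finally, let $\Theta=\zeta$ on $(-\infty,0]$ and $\Theta=1$ on $[0,\infty)$. Since $\Theta$ is nondecreasing, \eqref{weak} gives
\[
\frac d{dt}\int\Theta(x-y)\,dm\ge\int\Theta'w\,dm\ge-CF_- .
\]
Integrating in time and using \eqref{p1} and \eqref{tails}, we obtain \eqref{p3}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
By the symmetry $(t,x)\mapsto(-t,-x)$ it suffices to consider $t\ge0$. Let $m_n$ be solutions with $\|m_n(0)-c\delta_0\|_*\to0$. Their total momenta tend to $c$, so we may use the upper bound $M=c+1$.

Take $k=0$ and $t_0=0$. Lemma \ref{mod} provides modulation curves with $y_n(0)\to0$ and $D_n(0)+J_n(0)+Q_n(0)\to0$. Continue $y_n$ up to the first time $\tau_n\le\infty$ at which $D_n+J_n=\delta$.

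Let $t_n\in[0,\tau_n]$ be any finite times. By Proposition \ref{pers}, $J_n(t_n)\to0$ and $m_n(t_n,[y_n-\varepsilon,y_n+\varepsilon])\to c$ for every small $\varepsilon$. Since the total momentum tends to $c$, this gives $\|m_n(t_n)-c\delta_{y_n(t_n)}\|_*\to0$. In particular $D_n(t_n)+J_n(t_n)\to0$, so $\tau_n=\infty$ for large $n$. As the times $t_n$ are arbitrary, the theorem follows. \qed

\section{Formation of pulsons}\label{s4}

In this section $m$ is a fixed solution with $k$ leading pulsons.

\begin{defn}
A sequence $(t_n,z_n)$ with $t_n\to+\infty$ is a \emph{front of size $P>0$} if, for every $\varepsilon>0$,
\[
\limsup_n m(t_n,(z_n+\varepsilon,\infty))\le s_k,\qquad\liminf_n m(t_n,(z_n-\varepsilon,\infty))\ge s_k+P .
\]
\end{defn}

By \eqref{gap}, every front satisfies
\begin{equation}\label{front}
x_k(t_n)-z_n\to\infty,\qquad m(t_n,(z_n+\varepsilon,\infty))\to s_k,\qquad m^k(t_n,(z_n+\varepsilon,\infty))\to0 .
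\end{equation}

\subsection{Existence of a front}

\begin{lem}\label{birth}
If $\limsup_{t\to+\infty}X(t,s)/t>0$ for some $s\in(s_k,M)$, then there is a front of positive size.
\end{lem}

\begin{proof}
Choose $v>0$ with $\limsup X(t,s)/t>8v$, and $L_1>0$ with $Mg(L_1)\le v$. Let
\[
\lambda:=\inf\Big\{\frac{g(y)-g(y+\ell)}{\omega(\ell)}:\ 0\le y\le L_1,\ \ell>0\Big\}.
\]
Then $\lambda>0$. Indeed, $f(x)/x$ is bounded below on $(0,L_1+1]$, and $\omega(\ell)\le C\min\{\ell^2,1\}$.

Let $\eta_v$ be given by Lemma \ref{AM} with $\kappa=v$. Fix $\eta\in(0,s-s_k)$ with $2\eta\le\min\{v,\lambda v,\eta_v\}$, and set $Z(t):=X(t,s_k+\eta)$. By \eqref{gap}, $m^k(t,(Z,\infty))\le2\eta$ for large $t$. The function $Z(t)-8vt$ is locally bounded and unbounded above. Hence there are $t_n\to+\infty$ such that
\begin{equation}\label{record}
Z(t)\le Z(t_n)-8v(t_n-t)+1\qquad\hbox{for all }t\in[0,t_n].
\end{equation}
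We shall prove that $(t_n,Z(t_n))$ is a front of size $\eta$.

\textbf{Step 1: No momentum far ahead.} Fix $T>0$. We claim that
\begin{equation}\label{ahead}
\begin{gathered}
\hbox{if }\ t_n'\in[t_n-T,t_n]\ \hbox{ and }\ y_n\ge Z(t_n)-8v(t_n-t_n')+L_1+1,\\
\hbox{then }\ m^k(t_n',(y_n+1,\infty))\to0 .
\end{gathered}
\end{equation}
Let $z(t):=y_n-4v(t_n'-t)$. By \eqref{record}, $z(t)\ge Z(t)+L_1+4v(t_n'-t)$ for $0\le t\le t_n'$. Thus, for large $t$ and $x>z(t)$,
\[
g*m^k(x)\le2\eta+Mg(L_1)\le2v=\dot z-2v .
\]
For every large $T_1$, Lemma \ref{AM} therefore gives $J(t_n')\le J(T_1)+C\int_{T_1}^\infty e$. As $n\to\infty$ we have $z(T_1)\to+\infty$, and so $J(T_1)\to0$. Letting $T_1\to\infty$ and using \eqref{Jmass}, we obtain \eqref{ahead}.

\textbf{Step 2: A lower bound for the speed of the front.} Fix $\ell_0>0$ and set $L_2:=L_1+3$. The function $\Psi(\ell):=\int_1^\ell dx/\omega(x)$ is an increasing bijection from $(0,\infty)$ onto $\R$. Define $\ell_1$ by $\Psi(\ell_1)=\Psi(\ell_0)-\lambda L_2-1$, and take any $\varepsilon\in(0,\eta)$ with $2\varepsilon\le\lambda v\,\omega(\ell_1)$. Suppose that, along a subsequence,
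\begin{equation}\label{contra}
X(t_n,s_k+\varepsilon)-Z(t_n)\ge\ell_0 .
\end{equation}
Let $\alpha(t)<\beta(t)$ be the characteristics passing through $Z(t_n)$ and $X(t_n,s_k+\varepsilon)$ at time $t_n$, and set $\ell:=\beta-\alpha$. We work on $[t_n-T,t_n]$, where $T$ is fixed and $n$ is large.

By \eqref{gap} and the boundedness of the speeds, $x_k-\beta\to\infty$ uniformly on this interval. Hence $m-m^k$ contributes $o(1)$ to $u(\alpha)$ and $u(\beta)$. By \eqref{flux} and \eqref{gap},
\begin{equation}\label{small}
m^k(t,(\alpha,\infty))\le2\eta,\qquad m^k(t,(\beta,\infty))\le\varepsilon+o(1).
\end{equation}

On the other hand, for each fixed $L'$ the interval $[\beta(t_n),x_k(t_n)-L']$ carries momentum at least $\varepsilon-o(1)$ at time $t_n$. Take $L'=2MT+2$ and follow this interval backward. Proposition \ref{gwp}(1) gives $m^k(t,[\beta(t),\infty))\ge e^{-C_0T}\varepsilon/2$ on $[t_n-T,t_n]$. So, for large $n$, the hypothesis of \eqref{ahead} cannot hold with $y_n=\beta(t_n')-2$ for any $t_n'$ in this interval. Since $\beta(t_n)\ge Z(t_n)$, we conclude that
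\[
\beta(t_n)-\beta(t_n-\tau)\ge8v\tau-L_2\qquad\hbox{for all }\tau\in[0,T].
\]
Let $A(t):=m(t,[\alpha-L_1,\alpha])$. By \eqref{small},
\[
\dot\beta\le Ag(\ell)+Mg(L_1)+2\eta+o(1)\le Ag(\ell)+3v .
\]
Therefore
\begin{equation}\label{push}
\int_{t_n-\tau}^{t_n}A\,g(\ell)\,dt\ge5v\tau-L_2\qquad\hbox{for all }\tau\in[0,T].
\end{equation}

\textbf{Step 3: Compression.} We have $\dot\ell=\int\big(g(\beta-x)-g(\alpha-x)\big)dm(x)$. The integrand is nonpositive for $x\le\alpha$, and at most $-\lambda\omega(\ell)$ on $[\alpha-L_1,\alpha]$. It is at most $\omega(\ell)$ on $(\alpha,\beta]$, and at most $1$ elsewhere. Thus
\[
\dot\ell\le-(\lambda A-2\eta)\,\omega(\ell)+2\varepsilon .
\]
As long as $\ell\ge\ell_1$, this gives $\frac d{dt}\Psi(\ell)\le-\lambda A+2\lambda v$. We integrate backward from $t_n$, using \eqref{contra}, \eqref{push} and $g\le1$:
\[
\Psi(\ell(t_n-\tau))\ge\Psi(\ell_0)-\lambda L_2+3\lambda v\tau>\Psi(\ell_1)+3\lambda v\tau .
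\]
By continuity this holds for all $\tau\in[0,T]$. Inserting it in \eqref{push}, we get
\[
5vT-L_2\le M\int_0^Tg\big(\Psi^{-1}(\Psi(\ell_1)+3\lambda v\tau)\big)\,d\tau .
\]
The right-hand side is $o(T)$ as $T\to\infty$. For large $T$ this is a contradiction, so \eqref{contra} fails for all large $n$.

Hence $m(t_n,(Z(t_n)+\ell_0,\infty))\le s_k+\varepsilon$ for large $n$, where $\ell_0$ and then $\varepsilon$ can be taken arbitrarily small. Since $m(t_n,[Z(t_n),\infty))\ge s_k+\eta$, the lemma is proved.
\end{proof}

\subsection{Rigidity of maximal fronts}
If fronts exist, a diagonal argument shows that the set of their sizes has a maximum.

\begin{lem}\label{rigid}
If $(t_n,z_n)$ is a front of maximal size $c$, then $m(t_n,\cdot+z_n)\rightharpoonup c\delta_0$.
\end{lem}

\begin{proof}
Pass to a subsequence along which $m(t_n,\cdot+z_n)\rightharpoonup\sigma$. By \eqref{front}, $\sigma((0,\infty))=0$ and $\sigma(\{0\})\ge c$. The subsequence is a front of size $\sigma(\{0\})$, so $\sigma(\{0\})=c$.

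Suppose that $\sigma([-R,-r])>0$ for some $0<r<R$. For $0<\varepsilon<r/4$, let $\alpha_n$ and $\alpha_n^\pm$ be the characteristics starting at time $t_n$ from $z_n$ and $z_n\pm\varepsilon$. Consider the characteristics starting from $(z_n-\varepsilon,z_n+\varepsilon)$ and from $(z_n-R-1,z_n-\frac r2)$. By Proposition \ref{gwp}(1), on $[t_n,t_n+1]$ both families carry momentum bounded below, and the distances between the two families stay in a compact subset of $(0,\infty)$. For large $n$ these bounds do not depend on $\varepsilon$. By \eqref{flux} and (G2), there is $P>0$, independent of $\varepsilon$, such that
\[
\liminf_nm\big(t_n+1,(\alpha_n^-(t_n+1),\infty)\big)\ge s_k+c+P .
\]

In contrast, $m(t_n,(z_n+\varepsilon,z_n+R'])\to0$ for every $R'$, and $f$ vanishes at infinity. So the flux \eqref{flux} through $\alpha_n^+$ tends to zero on $[t_n,t_n+1]$, and
\[
m\big(t_n+1,(\alpha_n^+(t_n+1),\infty)\big)\to s_k .
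\]
Since $|\alpha_n^\pm-\alpha_n|\le e^{C_0}\varepsilon$ and $\varepsilon$ is arbitrary, $(t_n+1,\alpha_n(t_n+1))$ is a front of size $c+P$. This contradicts the maximality of $c$.
\end{proof}

\section{Resolution into a train of pulsons}\label{s5}

\subsection{Inductive argument}

\begin{prop}\label{induct}
Suppose that $m$ has $k$ leading pulsons and that $\limsup_{t\to+\infty}X(t,s)/t>0$ for some $s\in(s_k,M)$. Then $m$ has $k+1$ leading pulsons, the first $k$ being unchanged.
\end{prop}

\begin{proof}
By Lemma \ref{birth} there is a front $(t_n,z_n)$ of maximal size $c$. We apply Section \ref{s3} with this value of $c$.

\textbf{Step 1: Persistence.} Lemmas \ref{rigid} and \ref{mod} provide modulation curves $y_n$ starting at time $t_n$, with $y_n(t_n)-z_n\to0$. At time $t_n$ we have $D_n+Q_n\to0$, and $J_n\to0$ by \eqref{front}. Continue $y_n$ up to the first time $\tau_n\le\infty$ at which $D_n+J_n=\delta$. Proposition \ref{pers} applies on $[t_n,\tau_n)$, with $\Sigma_n\to0$.

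Let $t_n'\in[t_n,\tau_n]$ be any finite times. By \eqref{p2}, \eqref{p3} and \eqref{gap}, the sequence $(t_n',y_n(t_n'))$ is again a front of size $c$. Thus $D_n(t_n')\to0$ by Lemma \ref{rigid}, and $J_n(t_n')\to0$ by \eqref{p1}. It follows that $\tau_n=\infty$ for large $n$.

\textbf{Step 2: The new trajectory.} Since the times $t_n'\ge t_n$ are arbitrary, the definition of a front gives
\[
\sup_{t\ge t_n}\big|y_n(t)-X(t,s_k+\tfrac c2)\big|\to0 .
\]
By the uniqueness in Lemma \ref{mod}, the curves $y_n$ with $n$ large agree on their common domains. They define a single curve $x_{k+1}$, which we extend to a $C^1$ function on $[0,\infty)$. We set $c_{k+1}:=c$.

Every sequence of times tending to infinity has a subsequence $t_n'\ge t_n$, along which $(t_n',x_{k+1}(t_n'))$ is a maximal front. Hence Lemma \ref{rigid}, Lemma \ref{mod} and \eqref{front} give properties (a) and (b) of Definition \ref{lead}.

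\textbf{Step 3: Property (c).} By \eqref{p1}, $F_-$ is integrable at infinity. Fix $L'>1$. By Lemma \ref{mod}, for large $t$,
\[
-2M\le w(t,\xi)\le-\tfrac c2\omega(\tfrac\rho2)\qquad\hbox{for }-L'\le\xi\le-\tfrac\rho2 .
\]
Thus there is $T'>0$ such that every characteristic with $\xi\in[-L',-1]$ at a large time $t$ has crossed $[-\frac{7\rho}8,-\frac{5\rho}8]$ during $[t-T',t]$. It has spent a time at least $\rho/(8M)$ in this interval, on which $\zeta'$ is bounded below. By Proposition \ref{gwp}(1),
\[
m(t,[x_{k+1}-L',x_{k+1}-1])\le C\int_{t-T'}^tF_- .
\]
The right-hand side is integrable at infinity, which proves (c).
\end{proof}

\subsection{End of the proof of Theorem \ref{T2}}
Starting from $k=0$, we apply Proposition \ref{induct} as long as its hypothesis holds. Let $N\le\infty$ be the number of steps, and $s_N:=\sum_jc_j\le M$. The speeds are nonincreasing because $x_j-x_{j+1}\to\infty$. By Definition \ref{lead},
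\begin{equation}\label{levels}
\begin{aligned}
X(t,s)-x_j(t)&\to0&&\hbox{for }s\in(s_{j-1},s_j),\\
|X(t,s)-x_j(t)|&\to\infty&&\hbox{for }s\notin[s_{j-1},s_j].
\end{aligned}
\end{equation}
Let $r(t)$ be the image under $X(t,\cdot)$ of Lebesgue measure on $(s_N,M)$. Then $0\le r(t)\le m(t)$. By \eqref{levels} and dominated convergence,
\begin{equation}\label{dec}
\|m(t)-S(t)-r(t)\|_*\to0,\qquad E(m(t))-\sum_jc_j^2-E(r(t))\to0 .
\end{equation}

\textbf{Proof of (1).} For $s\in(s_N,M)$ we have $\limsup X(t,s)/t\le0$. If $N<\infty$, this is the reason the induction stops. If $N=\infty$, it follows from \eqref{levels}, since $x_j(t)/t\to c_j$ and $c_j\to0$. As $X(t,s)\ge X(0,s)$, we conclude that $X(t,s)/t\to0$. Hence $r(t,\{|x|>\beta t\})\to0$ for all $\beta>0$. Since $g,g',g''\in C_0(\R)$, this and \eqref{dec} give (1).

\textbf{Proof of (2).} Let $\beta,T>0$. Take a nondecreasing $\phi\in C^1(\R)$ with bounded derivative, $0\le\phi\le4\beta T$, and $\phi'=1$ on $[-\beta T,\beta T]$. By \eqref{weak},
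\[
\int_0^T\int_{|x|\le\beta T}u\,dm\,dt\le4\beta TM .
\]
For $t\le T$ we have
\[
E(r(t))\le\int u\,dr(t)\le\int_{|x|\le\beta T}u\,dm+Mr(t,\{|x|>\beta t\}).
\]
Letting $T\to\infty$ and then $\beta\to0$, we obtain
\begin{equation}\label{avg}
\frac1T\int_0^TE(r(t))\,dt\to0 .
\end{equation}
Now $\sup_xr(t,[x,x+1])^2\le E(r(t))/g(1)$. Since $g,g',g''\in C_0(\R)$, it follows that for every $\varepsilon>0$
\begin{equation}\label{sup}
\|g*r(t)\|_{W^{2,\infty}}\le C_\varepsilon E(r(t))^{1/2}+\varepsilon .
\end{equation}
Together with \eqref{dec} and \eqref{avg}, this proves (2).

\textbf{Proof of (3).} If $b=2$, then $E(m(t))$ is constant, so $E(r(t))$ converges by \eqref{dec}. By \eqref{avg} its limit is zero. Thus $\sum_jc_j^2=E(m_0)$, and $\|u-g*S\|_{W^{2,\infty}}\to0$ by \eqref{sup}. Finally, $|E(m-S)|\le2M\|u-g*S\|_{L^\infty}\to0$. \qed

\subsection{Proof of Theorem \ref{T3}}
Let $R(t)$ be the characteristic starting from $R_0$. It is the largest point of the support of $m(t)$. Set $\ell:=R(t)-x$, $\kappa:=\frac32a$, and
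\[
\mathcal N(t):=\int\big(1-(\ell/\rho_0)^\kappa\big)_+dm(t).
\]
We claim that $\mathcal N$ is nondecreasing if $\rho_0$ is small.

Along characteristics, either $\ell\equiv0$, or $\ell>0$ and $\dot\ell/\ell$ is bounded. So $\mathcal N$ is locally Lipschitz and, for almost every $t$,
\[
\dot{\mathcal N}=\int_{\ell<\rho_0}\Big[-au_x-\Big(\frac\ell{\rho_0}\Big)^\kappa\Big(-au_x+\kappa\frac{u(R)-u(x)}\ell\Big)\Big]dm ,
\]
where the second term is zero when $\ell=0$. The bracket is linear in $u$. We write $u=u_1+u_2$, where $u_1$ is generated by the momentum in $\{\ell<\rho_0\}$.

The function $u_2$ is nonincreasing on $(R-\rho_0,\infty)$, so its contribution is non-negative. For $u_1$, the first term integrates to zero because $g'$ is odd. In the inner parentheses, a unit source at distance $\ell'\in[0,\rho_0)$ from $R$ contributes
\[
-ag'(\ell'-\ell)+\kappa\,\frac{g(\ell')-g(\ell'-\ell)}\ell=-a\gamma\Big(\frac{\ell'}2+\frac\ell4\Big)+aO\big((\ell+\ell')^2\big).
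\]
This is nonpositive if $\rho_0$ is small in terms of $g$. The claim follows.

Consequently $m(t,[R-\rho_0,R])\ge\mathcal N(0)>0$ and $\dot R\ge g(\rho_0)\mathcal N(0)$ for all $t\ge0$. For $s<\mathcal N(0)$ we have $X(t,s)\in[R-\rho_0,R]$, so Proposition \ref{induct} gives $N\ge1$. These quantiles stay at bounded distance from each other, and hence \eqref{levels} forces $c_1\ge\mathcal N(0)$. \qed

\subsection{Proof of Corollary \ref{C1}}
By Theorem \ref{T1}, we may assume that $|M-c|\le\varepsilon/3$ and that, at each time, some interval of length one carries momentum more than $M-\varepsilon/3$. Then the quantiles $X(t,s)$ with $s\in I:=(\varepsilon/3,M-\varepsilon/3)$ stay within distance one of each other. By \eqref{avg}, $I$ does not meet $(s_N,M)$. By \eqref{levels}, $I$ is contained in a single interval $[s_{j-1},s_j]$. Hence $M\ge c_1\ge c_j\ge M-2\varepsilon/3$, and both assertions follow. \qed

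\section{Appendix}

\subsection{Proof of Proposition \ref{gwp}}\label{a1}
The functions $g$ and $g'$ are bounded and Lipschitz. So \eqref{lag} is a locally Lipschitz differential equation for $(q-\mathrm{id},p)$ in $C_b(\R)^2$, and $p$ stays positive. Since $g'$ is odd, $\int u_x\,dm=0$, and hence $\int p\,dm_0$ is constant. This gives the bounds on $u$. They imply global existence and item (1).

The first line of \eqref{weak} follows by differentiating $\int\phi(t,q)p\,dm_0$, and the second by symmetrizing $\iint\phi(y)g'(y-x)\,dm\,dm$. The same symmetrization, applied to the indicator of an open or closed half-line of initial positions, gives item (3). Finally, $\frac d{dt}E(m)=2(1-a)\int uu_x\,dm$, which vanishes for $b=2$. \qed

\subsection{Proof of Lemma \ref{mod}}\label{a2}
As $\sigma\rightharpoonup c\delta_0$, the function $y\mapsto\int(x-y)\zeta(x-y)\,d\sigma$ tends to $-cy$ in $C^1([-\frac\rho2,\frac\rho2])$. This gives the first two assertions. The implicit function theorem gives the continuation. Differentiating \eqref{orth} with \eqref{weak}, we find
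\[
\dot y\int(\zeta+\xi\zeta')\,dm=\int\big((\zeta+\xi\zeta')u-a\xi\zeta u_x\big)\,dm .
\]
Since $g,g',g''\in C_0(\R)$ and the total momentum is bounded, $u(t,y+\cdot)=cg+o(1)$ in $C^2_{loc}$. Hence $\dot y=c+o(1)$, and the expansion of $w$ follows. \qed

\subsection{Proof of Lemma \ref{AM}}\label{a3}
The function $G$ is $C^1$, bounded and nondecreasing, and $G'(y)\ge2K(1+y^2)^{-1}G(y)$. By (G1),
\begin{equation}\label{G1}
\big(G(y)-G(x)\big)f(y-x)\le\frac{C_g}{2K}G'(y)\qquad\hbox{for }x\le0<y .
\end{equation}
We also have
\begin{equation}\label{G2}
\big(G(y)-G(x)\big)f(y-x)\le C_KG'(y)\qquad\hbox{for }0<x<y .
\end{equation}
For $y\le2$ this follows from $G\le C_KG'$. For $y\ge2$, note that $G'$ is comparable to $x^{-2}$ on $[1,\infty)$. If $x\le y/2$, we use $f(y-x)\le Cy^{-2}$ and the boundedness of $G$. If $x>y/2$, we use $G(y)-G(x)\le C_K(y-x)y^{-2}$ and the boundedness of $sf(s)$.

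Choose $K:=2aMC_g/\kappa$, $\eta_\kappa:=\kappa/(4aC_K)$, and $L\ge2$ with $Mg(L-1)\le\kappa$. We apply \eqref{weak} to $\phi=G(x-z)\theta$.

On the support of $\theta$ we have $u\le g*m^k+\kappa$. By \eqref{AMhyp}, $u-\dot z\le-\kappa$ wherever $G'(x-z)\theta\ne0$. The derivatives of $\theta$ are bounded and supported in $[x_k-L-1,x_k-L]$. Therefore
\[
\int(\phi_t+u\phi_x)\,dm\le-\kappa\int G'(x-z)\,\theta\,dm+Ce(t).
\]
Since $\theta$ is nonincreasing in space, $\phi(y)-\phi(x)\le\big(G(y-z)-G(x-z)\big)\theta(y)$ for $x<y$. We use \eqref{G1} when $x\le z$. When $x>z$ we use \eqref{G2} and the first condition in \eqref{AMhyp}. The double integral term in \eqref{weak} is then at most
\[
a\Big(\frac{MC_g}{2K}+C_K\eta_\kappa\Big)\int G'(y-z)\,\theta\,dm=\frac\kappa2\int G'(y-z)\,\theta\,dm .
\]
Adding the two bounds proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{CH} R. Camassa and D. D. Holm, \emph{An integrable shallow water equation with peaked solitons}, Phys. Rev. Lett. 71 (1993), 1661--1664.

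\bibitem{CQ} Y. Chen and Z. Qiao, \emph{Orbital stability of peakons for the $b$-family of equations}, arXiv:2612.21373 (2026).

\bibitem{CS} A. Constantin and W. A. Strauss, \emph{Stability of peakons}, Comm. Pure Appl. Math. 53 (2000), 603--610.

\bibitem{DHH} A. Degasperis, D. D. Holm and A. N. W. Hone, \emph{Integrable and non-integrable equations with peakons}, in Nonlinear Physics: Theory and Experiment II, World Scientific, 2003, 37--43.

\bibitem{ET} J. Eckhardt and G. Teschl, \emph{On the isospectral problem of the dispersionless Camassa--Holm equation}, Adv. Math. 235 (2013), 469--495.

\bibitem{EM} K. El Dika and L. Molinet, \emph{Stability of multipeakons}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1517--1532.

\bibitem{FH} O. B. Fringer and D. D. Holm, \emph{Integrable vs. nonintegrable geodesic soliton behavior}, Phys. D 150 (2001), 237--263.

\bibitem{HS} D. D. Holm and M. F. Staley, \emph{Wave structure and nonlinear balances in a family of evolutionary PDEs}, SIAM J. Appl. Dyn. Syst. 2 (2003), 323--380.

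\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001), 219--254.

\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. 231 (2002), 347--373.

\bibitem{Mo} L. Molinet, \emph{A Liouville property with application to asymptotic stability for the Camassa--Holm equation}, Arch. Ration. Mech. Anal. 230 (2018), 185--230.

\bibitem{Mo2} L. Molinet, \emph{A rigidity result for the Holm--Staley $b$-family of equations with application to the asymptotic stability of the Degasperis--Procesi peakon}, Nonlinear Anal. Real World Appl. 50 (2019), 675--705.

\bibitem{Pa} J. M. Palacios, \emph{Orbital and asymptotic stability of a train of peakons for the Novikov equation}, Discrete Contin. Dyn. Syst. 41 (2021), 2475--2518.

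\end{thebibliography}
\end{document}
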